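# The sharp approximation rate for absolutely continuous spectrum of limit-periodic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a CMV, Jacobi or one-dimensional Schrödinger operator approximated by $q_n$-periodic operators with error $O(\varepsilon_n)$, where $\varepsilon_n$ is nonincreasing and $\varepsilon_n=O(q_{n+1}^{-p})$ for some $p>2$. We prove that the spectrum is purely absolutely continuous whenever $\sum q_n^{-1}\log(1/\varepsilon_n)=\infty$. The condition is sharp: whenever the series converges, there are CMV and discrete Schrödinger examples with no absolutely continuous spectrum. For small perturbations of a periodic operator a polynomial rate suffices, and the critical exponent is $2$.

## 1. Introduction

We treat three classes of operators:

- **(C)** extended CMV matrices with Verblunsky coefficients $\alpha$, $\|\alpha\|_\infty<1$, in the conventions of [FOV, S];
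- **(J)** Jacobi matrices $(Au)_m=a_{m-1}u_{m-1}+b_mu_m+a_mu_{m+1}$ on $\ell^2(\mathbb Z)$, with $a,b$ real and bounded and $\inf a>0$;
- **(S)** operators $-d^2/dt^2+V$ on $L^2(\mathbb R)$, with $V$ real, bounded and continuous.

Discrete Schrödinger operators are the case $a\equiv1$ of (J). Let $d(A,B)$ be the sup-norm distance between the coefficients of $A$ and $B$. A *period sequence* is a sequence $q_0,q_1,\dots$ of positive numbers, integers in cases (C) and (J), with $q_{n+1}/q_n\in\{2,3,\dots\}$. Throughout, $A_n$ denotes an operator with $q_n$-periodic coefficients.

### Previous results

The classical sufficient condition for purely absolutely continuous (a.c.) spectrum is the Pastur–Tkachenko condition
$$e^{\eta q_{n+1}}\,d(A,A_n)\to0\quad\text{for every }\eta>0 .$$
Its sufficiency is due to Pastur and Tkachenko [PT] for (S), to Egorova [E] for (J), and to Fillman, Ong and VandenBoom [FOV, Theorem 1.3] for (C). Fillman and Lukic [FL] showed that it makes the spectrum homogeneous.

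The best improvement I know of is due to Gomez Solis [G1]. For Jacobi matrices, he obtains homogeneous, purely a.c. spectrum if
$$q_{n+1}^3e^{\eta q_n}\,d(A,A_n)\to0\tag{1}$$
for a sufficiently large $\eta$, depending on the size of the coefficients. For (S) he proves ballistic transport under the same condition with $q_{n+1}^2$ in place of $q_{n+1}^3$ [G2].

In the other direction, limit-periodic operators can have pure point spectrum [P, DG], or singular continuous spectrum and positive Lyapunov exponent [A]. The introduction of [FOV] asks to what extent the transition can be characterized by the rate of approximation.

### New results

Call $A$ **tame** if all of the following hold.

1. Its spectrum $\Sigma$ is purely absolutely continuous.
2. $\Sigma$ is homogeneous: there are $\tau,s_0>0$ with $|\Sigma\cap(x-s,x+s)|\ge\tau s$ for $x\in\Sigma$ and $0<s\le s_0$.
3. The Lyapunov exponent vanishes at every point of $\Sigma$.
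4. The density of states gives mass $O(|I|^{1/2})$ to intervals with $|I|\le 1$. In cases (C) and (J), so do the spectral measures of the basis vectors $\delta_m$, uniformly in $m$.

**Theorem A.** *Let $(q_n)$ be a period sequence. Let $(\varepsilon_n)$ be positive and nonincreasing, with $\varepsilon_n=O(q_{n+1}^{-p})$ for some $p>2$.*

*(a) If*
$$\sum_n\frac1{q_n}\log\frac1{\varepsilon_n}=\infty,\tag{2}$$
*then every $A$ in (C), (J) or (S) with $d(A,A_n)=O(\varepsilon_n)$ is tame.*

*(b) If the series converges and the $q_n$ are integers, there are both a CMV matrix and a discrete Schrödinger operator with $d(A,A_n)=O(\varepsilon_n)$, uniformly positive Lyapunov exponent, and no a.c. spectrum.*

In terms of rate functions, as used in [FOV], this reads as follows.

**Corollary.** *Let $\phi$ be positive and nonincreasing, with $\phi(x)=O(x^{-p})$ for some $p>2$. In each of the classes (C) and (J), the bound $d(A,A_n)=O(\phi(q_{n+1}))$ forces purely a.c. spectrum for all period sequences if and only if*
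$$\int_1^\infty\log\frac1{\phi(x)}\,\frac{dx}{x^2}=\infty .$$

This is the integral familiar from quasi-analyticity. The subexponential rate $\exp(-x/\log x)$ suffices, whatever the size of the coefficients. The rate $\exp(-x/(\log x)^{1+\delta})$ fails for every $\delta>0$.

Theorem A(a) follows from a more general statement.

**Theorem B.** *Let $A$ be in (C), (J) or (S), with $d(A,A_n)\le\varepsilon_n$ for some $\varepsilon_n>0$. If*
$$T_n:=\sum_{j\ge n}q_{j+1}^2\varepsilon_j<\infty\qquad\text{and}\qquad\sum_n\frac1{q_n}\log\frac1{T_n}=\infty,$$
*then $A$ is tame.*

For example, one may take $\varepsilon_n=Cq_{n+1}^{-2}e^{-\eta q_n}$ with any $\eta>0$, or even $\varepsilon_n=Cq_{n+1}^{-2}e^{-q_n/n}$. So Theorem B covers both (1) and the Pastur–Tkachenko condition.

**Theorem C.** *(a) Suppose that all bands of the $q_0$-periodic operator $A_0$ have length at least $\ell$, and that*
$$\sum_{n\ge0}(q_{n+1}/q_0)^2\,d(A,A_n)\le c\,\ell .\tag{3}$$
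*Then $A$ is tame. The constant $c>0$ is absolute in cases (J) and (S). In case (C) it depends only on a common bound $R<1$ for the moduli of all Verblunsky coefficients involved.*

*(b) The exponent $2$ cannot be lowered. Let $q_n=2^n$, and let $A_0$ be the free discrete Schrödinger operator or the CMV matrix with $\alpha\equiv\frac12$. For all $p\in(0,2)$ and $\lambda>0$ there are $A$ and $A_1,A_2,\dots$ with $\sum_{n\ge0}q_{n+1}^p\,d(A,A_n)\le\lambda$ such that $A$ has nonempty, purely singular spectrum in some open interval.*

I do not claim that the polynomial side condition in Theorem A is optimal. The counterexamples are proved only in the discrete classes.

The earlier proofs rest on exponentially small lower bounds for band lengths. Here we instead propagate a square-root bound on the density of states through all scales with no loss in the constant. This gives Theorem C(a). We then show that if (3) failed at all late scales, the Lyapunov exponent would have to become negative. This gives Theorem B.

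## 2. Preliminaries

All operators below are periodic or limit-periodic. Unless called absolute, constants may depend on common bounds for the coefficients, including bounds for $1/a_m$ and $1/(1-|\alpha_m|)$.

Write $\Sigma(A)$, $N_A$ and $\gamma_A$ for the spectrum, the integrated density of states and the Lyapunov exponent. The function $N_A$ is continuous and $\operatorname{supp}dN_A=\Sigma(A)$. We write $N_A(I)$ for the $dN_A$-measure of $I$.

**Conventions in case (C).** We use the spectral parameter $e^{iz}$, and lift spectra and measures $2\pi$-periodically to $\mathbb R$. With $\rho_m=(1-|\alpha_m|^2)^{1/2}$, the transfer matrices are
$$\frac{e^{-iz/2}}{\rho_m}\begin{pmatrix}e^{iz}&-\bar\alpha_m\\-\alpha_me^{iz}&1\end{pmatrix}.$$
For real $z=x$, their projective action on the circle, conjugated by the rotation through $x$, lifts to the Prüfer maps
$$f_m^x(\psi)=\psi+x-2\arg(1-\alpha_me^{i\psi}).\tag{4}$$
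These are increasing homeomorphisms of $\mathbb R$ commuting with translation by $2\pi$. We normalize $N_A$ as the rotation number
$$N_A(x)=\lim_{L\to\infty}(2\pi L)^{-1}f^x_{L-1}\circ\dots\circ f^x_0(0).$$

**Herglotz functions.** A Herglotz function $H:\mathbb C_+\to\mathbb C_+$ is *reflectionless* on $E\subset\mathbb R$ if $\operatorname{Re}H(t+i0)=0$ for a.e. $t\in E$. Each Herglotz function used here has a measure $\mu$ with
$$\operatorname{Im}H(x+iy)=\int\frac{y\,d\mu(t)}{(t-x)^2+y^2}.$$
The *diagonal functions* $H_m$ of $A$ are the diagonal Green functions $G(m,m;z)$ in cases (J) and (S), with $m\in\mathbb R$ for (S). In case (C) they are $\frac i2\langle\delta_m,(A+e^{iz})(A-e^{iz})^{-1}\delta_m\rangle$. Their measures are supported on $\Sigma(A)$. If all these measures are a.c., then $A$ has purely a.c. spectrum.

We use the following standard facts. See [S, Chapters 8, 10, 11] and [GZ] for (C), [T] for (J), and [PF, CS] for (S). Odd periods in (C) reduce to even ones by sieving [FOV, Section 3].

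**(F1) Thouless formula.** In cases (J) and (C), for all $z\in\mathbb C$,
$$\gamma_A(z)=\int U(z-t)\,dN_A(t)-c_A.\tag{5}$$
For (J), $U(z)=\log|z|$ and $c_A$ is the mean of $\log a_m$. For (C), $U(z)=\log|2\sin(z/2)|$, the integral is over one period, and $c_A$ is the mean of $\log\rho_m$. In all three cases,
$$\gamma_A(x+iy)-\gamma_A(x)=\int_{\mathbb R}\log\frac{|x+iy-t|}{|x-t|}\,dN_A(t).\tag{6}$$

**(F2) Floquet theory.** Let $A$ be $q$-periodic.

- The discriminant $\Delta$ is a real entire function of order at most one, and $\Delta\pm2$ have only real zeros.
- If $\Delta(z)=2\cos w$, then $q\gamma_A(z)=|\operatorname{Im}w|$.
- The spectrum is a union of *bands* with disjoint interiors, each mapped monotonically onto $[-2,2]$ by $\Delta$. On each band, $N_A$ increases from one multiple of $1/q$ to the next.
- The $H_m$ are reflectionless on $\Sigma(A)$. So is their mean over $m$, whose measure is $dN_A$.

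**(F3) Continuity.** If $d(A_n,A)\to0$, the Lyapunov exponents and the diagonal functions converge locally uniformly in $\mathbb C_+$.

**(F4) Ishii–Pastur theorem.** Almost every element of the hull of $A$ has no a.c. spectrum on $\{\gamma_A>0\}$.

We also use one result of Poltoratski and Remling.

**(PR)** [PR, Theorem 1.1(a)] *If $H$ is reflectionless on $E$, the singular part of its measure is carried by the set of points at which $E$ has Lebesgue density zero.*

**Lemma 1.** *Let $d=d(A,B)$. Put $\kappa=1$ for (S), $\kappa=3$ for (J), and $\kappa=2/(1-R)$ for (C), where $R<1$ bounds the moduli of the coefficients.*

*(a) $N_A(x-\kappa d)\le N_B(x)\le N_A(x+\kappa d)$. Hence $\Sigma(A)$ and $\Sigma(B)$ are within Hausdorff distance $\kappa d$.*

*(b) Let $A$ and $B$ have a common period, $x\in\Sigma(A)$, and $0<y\le1$. Then $\gamma_A(x+iy)\le C$. If moreover $D:=d+|x-x'|\le y/2$, then*
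$$\gamma_B(x'+iy)\le\gamma_A(x+iy)+CD/y .$$

*Proof.* (a) For (J) and (S) this is the min–max principle. For (C), changing $\alpha_m$ by at most $d$ changes (4) by at most $\kappa d$. So the Prüfer maps of $B$ at $x$ lie between those of $A$ at $x\pm\kappa d$, and monotonicity gives the claim.

(b) For (J) and (C), use (5). By (a), $dN_A$ can be transported to $dN_B$ with no mass moving farther than $\kappa d$. Also $t\mapsto U(t+iy)$ is $C/y$-Lipschitz, and $|c_A-c_B|\le Cd$.

For (S), the bound $\gamma_A(x+iy)\le C$ follows from Gronwall's inequality applied to $|u'|^2+\max(x,1)|u|^2$. Put $W=V_B-V_A+x-x'$, so that $\|W\|_\infty\le D$. For complex $\zeta$ with $|\zeta|<y/D$, the number $x+iy$ is not an eigenvalue of any self-adjoint Floquet fibre of $A$ perturbed by $\zeta W$. Thus the discriminant of $V_A+\zeta W$ at $x+iy$ avoids $[-2,2]$. The corresponding Lyapunov exponent is therefore a positive harmonic function of $\zeta$. Harnack's inequality at $\zeta=1$ gives $\gamma_B(x'+iy)\le(1+4D/y)\gamma_A(x+iy)$. ∎

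## 3. Thick sets

Call a closed set $E\subset\mathbb R$ *thick* if
$$\int_{\{t\notin E:\ y<|t-x|<s\}}\frac{dt}{|t-x|}\le\log\frac sy+1\qquad(x\in E,\ 0<y<s\le1).\tag{7}$$
This says that, seen from any point of $E$, the complement is essentially no larger than a half-line. Related integrals appear in the work of Carleson and Totik [CT] on Green's functions.

**Lemma 2.** *Let $E$ be thick.*

*(a) $|E\cap(x-s,x+s)|\ge e^{-2}s$ for $x\in E$ and $0<s\le1$.*

*(b) Let $H$ be reflectionless on $E$, with measure $\mu$ supported on $E$. Then $\mu$ is a.c., and there is an absolute constant $C_0\ge1$ such that*
$$\mu(I)\le C_0|I|^{1/2}\sup_{x\in E}\operatorname{Im}H(x+i)\qquad\text{for all intervals with }|I|\le5 .$$

*Proof.* (a) Take $y=e^{-2}s$. The integral of $1/|t-x|$ over $y<|t-x|<s$ equals $4$, and the complement of $E$ contributes at most $3$. So $E$ contributes at least $1$, while the integrand is at most $1/y$.

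(b) Absolute continuity follows from (a) and (PR).

Let $\xi(t)=\arg H(t+i0)\in[0,\pi]$, so that $\xi=\pi/2$ a.e. on $E$. Fix $x\in E$ and $0<y<1$. The Herglotz representation of $\log H$ gives
$$\log\left|\frac{H(x+iy)}{H(x+i)}\right|=\frac1\pi\int K(t-x)\Big(\xi(t)-\frac\pi2\Big)dt,\qquad K(u)=\frac u{u^2+y^2}-\frac u{u^2+1}.$$
We were free to subtract $\pi/2$ because $K$ is odd and integrable.

We have $|K(u)|\le1/|u|$. The integrals of $|K|$ over $|u|\le y$ and over $|u|\ge1$ are each at most $\log2$. By (7), the right side is at most $\frac12\big(\log(1/y)+1+2\log2\big)$. Hence
$$|H(x+iy)|\le2\sqrt e\,y^{-1/2}|H(x+i)| .$$

By (a), $E$ has harmonic measure at least $e^{-2}/(2\pi)$ at $x+i$. Since $\arg H$ is the Poisson integral of $\xi$, the number $\arg H(x+i)$ is bounded away from $0$ and $\pi$ by an absolute constant. Thus $|H(x+i)|\le C\operatorname{Im}H(x+i)$ with $C$ absolute.

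Finally, $\mu([x-y,x+y])\le2y\operatorname{Im}H(x+iy)$. Cut $I$ into six equal pieces and apply this to each piece that meets $E$. ∎

## 4. Proof of Theorem C(a)

Rescale the energy by the factor $4/\ell$, and multiply all densities of states by $q_0$. Write $\Sigma_n,N_n$ for the rescaled objects of $A_n$, and $\Sigma,N$ for those of $A$. Put $Q_n=q_n/q_0$. Each band of $A_0$ now has length at least $4$ and mass $1$, and each band of $A_n$ has mass $1/Q_n$.

Let $e_j=(4\kappa/\ell)\sup_{m,n\ge j}d(A_m,A_n)$. By Lemma 1(a),
$$N_m(x-e_j)\le N_n(x)\le N_m(x+e_j)\qquad(m,n\ge j).\tag{8}$$
We have $e_j\le(8\kappa/\ell)\sum_{m\ge j}d(A,A_m)$ and $\sum_{j\le m}Q_{j+1}^2\le\frac43Q_{m+1}^2$. So (3) gives $\sum_{j\ge1}Q_j^2e_{j-1}\le11\kappa c$. Set
$$M=9C_0,\qquad\ell_j=(2MQ_j)^{-2},$$
and choose $c=c(\kappa)$ so small that
$$\sum_{j\ge1}e_{j-1}/\ell_j\le1/60.\tag{9}$$

**Claim.** *For every $n$, the set $\Sigma_n$ is thick, and $N_n(I)\le M|I|^{1/2}$ whenever $|I|\le5$.*

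**Step 1: thickness implies the bound on $N_n$.** An interval of length less than $4$ meets at most two bands of $A_0$. By (8) and $e_0\le1$, every unit interval therefore has $N_n$-mass at most $2$. Hence
$$\int\frac{dN_n(t)}{(t-x)^2+1}\le4\sum_{k\ge0}\frac1{1+k^2}\le9 .$$
Now apply Lemma 2(b) to the rescaled mean of the diagonal functions of $A_n$, using (F2). The resulting constant $M$ does not depend on $n$.

**Step 2: the gaps of $\Sigma_n$.** We argue by induction, assuming the Claim for $n-1$ if $n\ge1$.

A *gap* is a component of $\mathbb R\setminus\Sigma_n$, possibly unbounded. On a gap, $N_n$ takes a constant value in $Q_n^{-1}\mathbb Z$, called its label. Distinct gaps have distinct labels. The *level* of a gap is the least $j\in\{0,\dots,n\}$ such that its label lies in $Q_j^{-1}\mathbb Z$.

*(i) Distinct gaps of level $0$ are more than $2$ apart.* Suppose $s<t$ lie in such gaps. By (8), $[s-e_0,t+e_0]$ contains a whole band of $A_0$. So $t-s\ge4-2e_0>2$.

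*(ii) A gap of level $j\ge1$ has length at most $2e_{j-1}$.* Otherwise, by (8), $N_{j-1}$ would equal the label on a nonempty open interval. The label would then lie in $Q_{j-1}^{-1}\mathbb Z$.

*(iii) If $1\le j\le n$ and $\ell_j\le|I|\le4$, then $I$ meets fewer than $1+(|I|/\ell_j)^{1/2}$ gaps of level at most $j$.* Indeed, $2e_{n-1}\le\ell_n/30\le|I|/30$ by (9). So (8) and the induction hypothesis give
$$N_n(I)\le M(|I|+2e_{n-1})^{1/2}<2M|I|^{1/2}=Q_j^{-1}(|I|/\ell_j)^{1/2}.$$
The labels of the gaps in question differ by at least $1/Q_j$, which proves (iii).

**Step 3: $\Sigma_n$ is thick.** Fix $x\in\Sigma_n$, and consider only gaps that meet $(x-1,x+1)$. Call such a gap *near* if it has level $0$, or if it has level $j\ge1$ and distance less than $\ell_j/4$ from $x$.

Let $G,G'$ be distinct near gaps, of levels $i\le j$ respectively. By (i), $j\ge1$. By (ii) and (9), $G'$ is contained in $(x-\ell_j/2,x+\ell_j/2)$. By (iii), $G$ does not meet this interval.

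Each gap lies on one side of $x$. It follows that $t\mapsto|t-x|$ is injective on the union of the near gaps. Their total contribution to the integral in (7) is therefore at most $\log(s/y)$.

Each remaining gap has some level $j\ge1$. Its distance from $x$ lies in $[2^k\ell_j/4,\,2^k\ell_j/2)$ for some $k\ge0$ with $2^k\ell_j<4$. For given $j$ and $k$, there are at most $2\cdot2^{k/2}$ such gaps by (iii). By (ii), each contributes at most $8e_{j-1}/(2^k\ell_j)$. By (9), their total contribution is at most
$$16\sum_{j\ge1}\frac{e_{j-1}}{\ell_j}\sum_{k\ge0}2^{-k/2}\le1 .$$
This proves (7), and with it the Claim.

**Step 4: passage to the limit.** By Lemma 1(a), $\Sigma_n\to\Sigma$ in Hausdorff distance and $N_n\to N$. In particular $N(I)\le M|I|^{1/2}$ for $|I|\le5$.

Given $x\in\Sigma$, choose $x_n\in\Sigma_n$ with $x_n\to x$. Every $t\notin\Sigma$ lies outside $\Sigma_n$ for large $n$. So Fatou's lemma shows that $\Sigma$ is thick. By Lemma 2(a), it is homogeneous.

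Next we show that the diagonal functions of $A$ are reflectionless on $\Sigma$. This is a known closure argument, also used in [G1]. Let $J$ be a bounded interval. The set $\Sigma$ lies within distance $e_n$ of $\Sigma_n$, and only $O(Q_n)$ bands of $A_n$ come within distance $1$ of $J$. Hence
$$|J\cap(\Sigma\setminus\Sigma_n)|=O(Q_ne_n)\to0 .$$

Fix $m$, and let $\xi_n$ and $\xi$ be the boundary arguments of $H_m$ for $A_n$ and $A$. By (F3) their Poisson integrals converge, so $\xi_n\to\xi$ weak-$*$ in $L^\infty$. Since $\xi_n=\pi/2$ a.e. on $\Sigma_n$, we get $\int_F\xi=\frac\pi2|F|$ for every bounded Borel set $F\subset\Sigma$. Thus $H_m$ is reflectionless on $\Sigma$.

Lemma 2(b) now shows that $A$ has purely a.c. spectrum. In cases (C) and (J), $\operatorname{Im}H_m(x+i)$ is bounded uniformly in $m$ and $x$. So Lemma 2(b) also gives the bound on the spectral measures.

Finally, return to the original units. We have $\gamma_{A_n}(x_n)=0$, and the Claim gives $N_{A_n}([x_n-s,x_n+s])\le C(\sqrt s+s)$ for all $s>0$, uniformly in $n$. By (6), for $0<y\le1$,
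$$\gamma_{A_n}(x_n+iy)\le C\int_0^\infty\frac{(\sqrt s+s)\,y^2}{s(s^2+y^2)}\,ds\le C'\sqrt y .$$
By (6) and (F3), $0\le\gamma_A(x)\le\gamma_A(x+iy)\le C'\sqrt y$. Hence $\gamma_A(x)=0$, and $A$ is tame. ∎

## 5. Proofs of Theorems B and A(a)

**Lemma 3.** *Let $A$ be $q$-periodic, $x\in\Sigma(A)$, and $u(y)=\cosh\big(q\gamma_A(x+iy)\big)$ for $y\ge0$.*

*(a) $u(ty)-1\le t\,(u(y)-1)$ for $0\le t\le1$.*

*(b) If $x$ is an endpoint of a band of length $b$, then $b\ge y/u(y)$.*

*Proof.* The identity $|2\cos w\mp2|=2(\cosh\operatorname{Im}w\mp\cos\operatorname{Re}w)$ gives
$$4u(y)=|\Delta(x+iy)-2|+|\Delta(x+iy)+2| .$$
Let $F=\Delta\pm2$. By (F2) and Hadamard's factorization theorem,
$$|F(x+iy)|^2=\beta\,y^{2k}\prod_{s}\Big(1+\frac{y^2}{(x-s)^2}\Big).\tag{10}$$
Here $\beta>0$, $k$ is the order of vanishing of $F$ at $x$, and $s$ runs over the other zeros of $F$.

Thus $|F(x+iy)|=(\sum_jc_jy^{2j})^{1/2}$ with all $c_j\ge0$. This is an $\ell^2$ norm of nonnegative convex functions of $y\ge0$, so it is convex. Hence $u$ is convex. Since $u(0)=1$, part (a) follows.

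For (b), choose the sign so that $F$ vanishes at the other endpoint of the band. Then $|F(x)|=4$, and (10) gives $4u(y)\ge|F(x+iy)|\ge4y/b$. ∎

**Proof of Theorem B.** The numbers $T_n$ decrease to $0$. We consider only large $n$, so that $T_n\le1$ and the coefficients of the $A_n$ obey common bounds. Define
$$\Gamma_n=\sup_{x\in\Sigma(A_n)}\gamma_{A_n}(x+iT_n)\in[0,\infty).$$
We claim that
$$\cosh(q_n\Gamma_n)\le2\quad\text{for infinitely many }n.\tag{11}$$

Write $q=q_{n+1}$. Then $d(A_n,A_{n+1})\le\varepsilon_n+\varepsilon_{n+1}\le T_n/q^2$. By Lemma 1(a), each $x'\in\Sigma(A_{n+1})$ is within $\kappa T_n/q^2$ of $\Sigma(A_n)$. So Lemma 1(b) gives
$$\gamma_{A_{n+1}}(x'+iT_n)\le\Gamma_n+Cq^{-2}.$$
Apply Lemma 3(a) to $A_{n+1}$ with $t=T_{n+1}/T_n$, and take the supremum over $x'$. We obtain
$$\cosh(q\Gamma_{n+1})-1\le\frac{T_{n+1}}{2T_n}\exp\big(q\Gamma_n+C/q\big).$$
If $\cosh(q\Gamma_{n+1})>2$, the left side is at least $\frac14e^{q\Gamma_{n+1}}$. With $s_n=\log(1/T_n)\ge0$, it follows in that case that
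$$\Gamma_{n+1}\le\Gamma_n+\frac C{q_{n+1}}-\frac{s_{n+1}-s_n}{q_{n+1}}.\tag{12}$$

Suppose that (11) fails. Then (12) holds for all $n\ge n_0$, for some $n_0$. The series $\sum1/q_n$ converges. On the other hand, summation by parts and $q_{n+1}\ge2q_n$ give
$$\sum_{n=n_0}^{m}\frac{s_{n+1}-s_n}{q_{n+1}}\ge-\frac{s_{n_0}}{q_{n_0+1}}+\frac12\sum_{n=n_0+1}^{m}\frac{s_n}{q_n}\longrightarrow\infty .$$
So $\Gamma_n\to-\infty$, which is impossible. This proves (11).

For $n$ as in (11), Lemma 3(b) shows that all bands of $A_n$ have length at least $\ell:=T_n/2$. Moreover,
$$\sum_{j\ge n}(q_{j+1}/q_n)^2\,d(A,A_j)\le T_n/q_n^2=2\ell/q_n^2 .$$
For large such $n$, this is at most $c\ell$. Theorem C(a), applied to $A_n,A_{n+1},\dots$, shows that $A$ is tame. ∎

**Proof of Theorem A(a).** Multiplying $\varepsilon_n$ by a constant does not affect (2), so assume $d(A,A_n)\le\varepsilon_n$. Choose $\sigma\in(0,1)$ with $p(1-\sigma)>2$. By monotonicity,
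$$T_n\le\varepsilon_n^\sigma\sum_jq_{j+1}^2\varepsilon_j^{1-\sigma}\le C\varepsilon_n^\sigma .$$
So (2) implies the hypothesis of Theorem B. ∎

## 6. Sharpness

We add independent random periodic layers to a periodic operator; random layers are also used in [DG]. Here their role is to prevent eigenvalues from clustering at any scale. The Thouless formula then keeps the Lyapunov exponent positive.

In this section, all operators are CMV or discrete Schrödinger, and all constants are absolute.

### 6.1. Eigenvalues do not cluster

Let $\Lambda=[m_1,m_2]$ be an interval of integers, and let $\theta\in\mathbb R^\Lambda$. In the Schrödinger case, let $\nu_\Lambda^\theta(x)$ be the number of eigenvalues $\le x$ of the restriction of $A-\operatorname{diag}\theta$ to $\Lambda$. In the CMV case, let
$$\nu_\Lambda^\theta(x)=(2\pi)^{-1}f_{m_2}^{x+\theta_{m_2}}\circ\dots\circ f_{m_1}^{x+\theta_{m_1}}(0).$$
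For $I=(x,x+r]$, put $\nu_\Lambda^\theta(I)=\nu_\Lambda^\theta(x+r)-\nu_\Lambda^\theta(x)$. These functions have four properties.

- **(N1)** $\nu^\theta_\Lambda(x)$ is a nondecreasing function of the numbers $x+\theta_m$, $m\in\Lambda$.
- **(N2)** For adjacent intervals, $|\nu^\theta_{\Lambda\cup\Lambda'}(x)-\nu^\theta_\Lambda(x)-\nu^\theta_{\Lambda'}(x)|\le1$.
- **(N3)** $\nu^\theta_\Lambda(I)\le|\Lambda|$ if $|I|\le2$.
- **(N4)** $\nu^0_{[0,L)}(x)/L\to N_A(x)$.

In the Schrödinger case, (N2) holds because the coupling between $\Lambda$ and $\Lambda'$ has one positive and one negative eigenvalue. In the CMV case, any composition $F$ of Prüfer maps satisfies $|F(\psi)-F(0)-\psi|<2\pi$, which gives (N2). There (N3) follows from $\nu_\Lambda^\theta(x+2\pi)=\nu_\Lambda^\theta(x)+|\Lambda|$.

The next lemma uses the idea, due to Klopp [K], that in one dimension a Wegner estimate and independence control clusters of eigenvalues. The Wegner estimate comes from monotonicity, in the manner of Stollmann [St].

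**Lemma 4.** *Let $|\Lambda|=q$, let the $\theta_m$ be independent and uniform on $[0,\tau]$, and let $I=(x,x+r]$, where $0<r\le\tau\le1$. Then*
$$\mathbb P\big(\nu_\Lambda^\theta(I)\ge7\big)\le q^5r^2/\tau^2 .$$

*Proof.* Let $\Lambda'\subset\Lambda$ be an interval, and put $g(\theta)=\nu^\theta_{\Lambda'}(x)$. Then $\nu^\theta_{\Lambda'}(I)=g(\theta+r\mathbf 1)-g(\theta)$. By (N1) and (N3), the oscillation of $g$ on $[0,\tau+r]^{\Lambda'}$ is at most $q$. The laws of $\theta$ and $\theta+r\mathbf 1$ have total variation distance at most $qr/\tau$. Therefore
$$\mathbb P\big(\nu^\theta_{\Lambda'}(I)\ge1\big)\le\mathbb E\,\nu^\theta_{\Lambda'}(I)\le q^2r/\tau .$$

Now suppose $\nu^\theta_\Lambda(I)\ge7$. Let $\Lambda'$ be the shortest initial segment of $\Lambda$ with $\nu^\theta_{\Lambda'}(I)\ge1$. By (N2) and (N3), $\nu^\theta_{\Lambda'}(I)<4$. By (N2) again, $\nu^\theta_{\Lambda\setminus\Lambda'}(I)\ge1$.

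So for one of fewer than $q$ ways of splitting $\Lambda$ in two, both parts have count at least $1$. For each fixed splitting, these two events are independent. A union bound finishes the proof. ∎

For a $q$-periodic real sequence $\theta$, define $A^\theta$ as follows. In the Schrödinger case, subtract $\theta$ from the potential. In the CMV case, replace $\alpha_m$ by $e^{i\varphi_m}\alpha_m$, where $\varphi$ is $q$-periodic and $\varphi_m=\theta_0+\dots+\theta_{m-1}$ for $0\le m<q$. These operations commute with each other, and $d(A,A^\theta)\le q\|\theta\|_\infty$.

On each *$q$-block* $\Lambda=[kq,(k+1)q)$,
$$\nu^0_\Lambda(I)\text{ computed for }A^\theta\quad=\quad\nu^\theta_\Lambda(I)\text{ computed for }A.\tag{13}$$
In the CMV case this follows from the substitution $\psi\mapsto\psi+\varphi_m$ in (4).

### 6.2. The construction

We use the following *model operators*.

- Schrödinger operators with constant potential $v\in[0,5]$. Here $\Delta(x)=x-v$.
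- CMV matrices with $\alpha\equiv v\in[\frac12,\frac45]$. Here $\Delta(x)=2\cos(x/2)/\sqrt{1-v^2}$, and the gap is $|x|<2\arcsin v$ modulo $2\pi$.
- CMV matrices with $\alpha_m=(-1)^mv$, for the same $v$. This translates the previous spectrum and density of states by $\pi$.

**Proposition 5.** *Let $B',B''$ be model operators of the same class. Let $(q_n)$ be a period sequence with $q_0\ge6$, and let $q_0^{-2}\ge\varepsilon_0\ge\varepsilon_1\ge\dots>0$. Let $B$ be the $q_0$-periodic operator with the coefficients of $B'$ on $[0,q_0/2)$ and those of $B''$ on $[q_0/2,q_0)$.*

*Then there are $A$ and $A_n$, with $d(A,B)\le q_0^{-2}$ and $d(A,A_n)\le\varepsilon_n$, such that on all of $\mathbb R$,*
$$\Big|N_A-\frac{N_{B'}+N_{B''}}2\Big|\le\frac C{q_0},\tag{14}$$
$$\gamma_A\ge\frac{\gamma_{B'}+\gamma_{B''}}2-C\sum_{n\ge0}\frac1{q_n}\log\frac{q_{n+1}}{\varepsilon_n}.\tag{15}$$

*Proof.* Put
$$\varepsilon_{-1}=q_0^{-2},\qquad\tau_n=\varepsilon_{n-1}q_n^{-2},\qquad r_n=\tau_n^2q_n^{-8}.$$
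Let $\theta^{(n)}$ be $q_n$-periodic, with entries uniform on $[0,\tau_n]$. Take the variables $\theta^{(n)}_m$, $n\ge0$, $0\le m<q_n$, to be independent.

Obtain $A_n$ from $B$ by applying $\theta^{(0)},\dots,\theta^{(n)}$, and let $A=\lim A_n$. Then
$$d(A,A_n)\le\sum_{j>n}\varepsilon_{j-1}/q_j\le\varepsilon_n,$$
and likewise $d(A,B)\le q_0^{-2}$.

*Proof of (14).* Let $N_*=(N_{B'}+N_{B''})/2$. By (N2) and (N4), a periodic operator satisfies $\big|\nu^0_\Lambda-|\Lambda|N\big|\le1$ whenever $|\Lambda|$ is a multiple of its period. The model operators have period at most $2$, so for them $\big|\nu^0_\Lambda-|\Lambda|N\big|\le C$ for every $\Lambda$.

Applying this to the two halves of $[0,q_0)$ gives $|N_B-N_*|\le C/q_0$. By the explicit discriminants, $N_*(I)\le C|I|^{1/2}$ for $|I|\le1$. Lemma 1(a) and $d(A,B)\le q_0^{-2}$ now give (14).

*Choice of the realization.* Consider the grid intervals $(jr_n,(j+1)r_n]$ that meet $[-10,10]$. There are at most $22/r_n$ of them. Call a $q_n$-block $\Lambda$ *bad* if $\nu^0_\Lambda(I)\ge7$ for $A$ and one of these intervals $I$.

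Condition on all layers except the $n$th. By (13) and Lemma 4, a given block is bad with probability at most $22q_n^5r_n/\tau_n^2=22q_n^{-3}$.

Let $\beta_n$ be the lower density of the set of $k\ge0$ for which the $k$th block is bad. Fatou's lemma and Markov's inequality give $\mathbb P(\beta_n>1/q_n)\le22q_n^{-2}$. These probabilities sum to less than $1$. We may therefore fix a realization with $\beta_n\le1/q_n$ for all $n$.

By (N2)–(N4), each grid interval satisfies $N_A(I)\le9/q_n+\beta_n\le10/q_n$. In the Schrödinger case $\Sigma(A)\subset[-10,10]$, and in the CMV case $dN_A$ is $2\pi$-periodic. Hence
$$N_A(I)\le C/q_n\quad\text{for every interval with }|I|\le4r_n.\tag{16}$$

*Proof of (15).* In the CMV case, all integrals below are over the circle. Let $U_0=\max(U,\log r_0)$, and note that $r_0=q_0^{-16}$.

The variation of $t\mapsto U_0(x-t)$ over $[-10,10]$, or over the circle, is at most $C\log q_0$, uniformly in $x$. Integration by parts, (14) and $U_0\ge U$ give
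$$\int U_0(x-t)\,dN_A(t)\ge\int U(x-t)\,dN_*(t)-C\frac{\log q_0}{q_0}.$$

The set $\{t:e^{U(x-t)}<s\}$ is an interval or arc of length at most $4s$. So (16) gives
$$\int(U_0-U)(x-t)\,dN_A(t)=\int_0^{r_0}N_A\big(\{t:e^{U(x-t)}<s\}\big)\frac{ds}s\le C\sum_{n\ge0}\frac1{q_n}\log\frac1{r_{n+1}} .$$

Here $r_{n+1}=\varepsilon_n^2q_{n+1}^{-12}$. Also $c_A=c_B=\frac12(c_{B'}+c_{B''})+O(1/q_0)$, because the layers do not change $|\alpha_m|$. Substituting these estimates into (5) proves (15). ∎

Every element of the hull of $A$ has the same $N$ and $\gamma$. It also obeys the same approximation bounds, with translates of the $A_n$. By (F4), after passing to such an element we may assume below that $A$ has no a.c. spectrum on $\{\gamma_A>0\}$.

### 6.3. The remaining proofs

**Proof of Theorem A(b).** Let $B',B''$ have potentials $0$ and $5$, or Verblunsky coefficients $\frac45$ and $(-1)^m\frac45$. In both cases the two spectra are disjoint; for CMV this is because $2\arcsin\frac45>\frac\pi2$. The function $\gamma_{B'}+\gamma_{B''}$ is thus positive and continuous. It is periodic or tends to infinity, so its infimum is positive.

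For large $n$ we have $\varepsilon_n\le q_{n+1}^{-2}$. Hence $\sum q_n^{-1}\log(q_{n+1}/\varepsilon_n)<\infty$. Apply Proposition 5 to a sufficiently late tail of the sequences $(q_n)$ and $(\varepsilon_n)$. Then (15) gives $\inf\gamma_A>0$, so there is no a.c. spectrum. The finitely many earlier approximants may be chosen arbitrarily. ∎

**Proof of the Corollary.** Put $\varepsilon_n=\phi(q_{n+1})$. For large $n$, the integral over $[q_n,q_{n+1}]$ is at most $q_n^{-1}\log(1/\varepsilon_n)$. So divergence of the integral implies (2).

Conversely, take $q_n=2^n$. For large $n$, the term $q_n^{-1}\log(1/\varepsilon_n)$ is at most four times the integral over $[q_{n+1},q_{n+2}]$. If the integral converges, Theorem A(b) therefore applies. ∎

**Proof of Theorem C(b).** Fix $p'\in(p,2)$. Let $Q$ be a large power of $2$, and put $h=Q^{-p'}$. Take $B'=A_0$, and let $B''$ have constant potential $h$, or constant Verblunsky coefficient $\frac12+h$.

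Apply Proposition 5 with periods $2^kQ$ and errors $(2^kQ)^{-2}$, $k\ge0$. The sum in (15) is $O(Q^{-1}\log Q)$.

Let $x_0=-2$ in the Schrödinger case and $x_0=\pi/3$ in the CMV case. This is the left edge of a band of $B'$. The corresponding edge for $B''$ is at least $x_0+h$. On $J=(x_0,x_0+h/2)$, the explicit discriminants give
$$N_{B'}(J)\ge c'\sqrt h,\qquad\inf_J\gamma_{B''}\ge c'\sqrt h,$$
with an absolute $c'>0$.

For large $Q$, the quantity $\sqrt h=Q^{-p'/2}$ is much larger than $Q^{-1}\log Q$. So (14) gives $N_A(J)>0$, and (15) gives $\gamma_A>0$ on $J$. Thus $A$ has nonempty, purely singular spectrum in $J$.

For $2^n<Q$, use $A_0$ as the $2^n$-periodic approximant. For $2^n\ge Q$, use the approximant from Proposition 5. Then
$$\sum_n2^{(n+1)p}\,d(A,A_n)\le\sum_{2^n<Q}2^{(n+1)p}(h+Q^{-2})+\sum_{2^n\ge Q}2^{(n+1)p}4^{-n}.$$
The right side tends to $0$ as $Q\to\infty$. ∎
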